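\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Pz}{\mathbf P_0}
\newcommand{\Pn}{\mathbf P_{\neq0}}
\newcommand{\dx}{\partial_x}
\newcommand{\dy}{\partial_y}
\newcommand{\dt}{\partial_t}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ka}{\kappa}
\newcommand{\al}{\alpha}
\newcommand{\ld}{\lambda}
\newcommand{\vt}{\vartheta}
\newcommand{\les}{\lesssim}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cI}{\mathcal I}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
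\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[KP-II on the torus at the critical regularity]
{Global well-posedness of the KP-II equation on the torus in the scaling critical space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{KP-II equation; normal form; Cole-Hopf transform; commuting flows; critical well-posedness}
\subjclass[2020]{35Q53, 37K10}

\begin{abstract}
We prove that the KP-II equation on the two-dimensional torus is globally well-posed in $H^{s,0}(\T^2)$ for every $-\frac12\le s<0$, for real mean-zero data of any size. The endpoint $s=-\frac12$ is scaling critical. The equation was known to be globally well-posed for $s=0$ and locally well-posed for $s>-\frac1{90}$. We describe one change of unknown in two ways: as an infinite multilinear series, and as a Cole-Hopf transformation in which the transverse variable plays the role of time. The series gives estimates at the critical regularity. The closed form gives convex conserved quantities, which control large solutions for all time.
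\end{abstract}

\maketitle

\section{Introduction}

We study the Cauchy problem for the Kadomtsev-Petviashvili II equation (KP-II) on the two-dimensional torus:
\begin{equation}\label{KP}
\begin{cases}
\dt u+\dx^3u+3\dx^{-1}\dy^2u=6u\dx u,\\
u|_{t=0}=u_0,
\end{cases}
\qquad (t,x,y)\in\R\times\T^2 .
\end{equation}
The unknown is real-valued and, as usual, has mean zero in $x$ for every $y$. We take $\T^2=(\R/2\pi\Z)\times(\R/\ell\Z)$ with $\ell=2\pi\sqrt3$. Then $U(t,x,y)=-6u(t,x,\sqrt3y)$ solves the equation in its customary form
$\dt U+\dx^3U+\dx^{-1}\dy^2U+U\dx U=0$ on $(\R/2\pi\Z)^2$.

For $s\in\R$, let $H^{s,0}_0(\T^2)$ be the space of real distributions with $\widehat u(0,\eta)=0$ for all $\eta$ and
\[
\|u\|_{H^{s,0}_0}^2=\sum_{\xi\ne0,\ \eta}|\xi|^{2s}|\widehat u(\xi,\eta)|^2<\infty .
\]
On the plane, the scaling $u\mapsto\mu^2u(\mu^3t,\mu x,\mu^2y)$ preserves the equation and the $\dot H^{-\frac12,0}$-norm. The critical space on the torus is therefore
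\[
X:=H_0^{-\frac12,0}(\T^2).
\]

Bourgain \cite{Bo} proved global well-posedness of KP-II in $L^2$, both on $\T^2$ and on $\R^2$; see \cite{MST} for $\R\times\T$. On $\R^2$, the local theory was extended to $s>-\frac13$ in \cite{IM,TT} and to $s>-\frac12$ in \cite{Ha}. Hadac, Herr, and Koch \cite{HHK} reached $s=-\frac12$, globally for small data and locally for large data. These arguments use dispersive estimates that fail on the torus. There, Bourgain's result stood for three decades, until Herr, Schippa, and Tzvetkov \cite{HST} obtained local well-posedness in $H_0^{s,0}(\T^2)$ for $s>-\frac1{90}$ by decoupling and short-time Strichartz estimates. To our knowledge this is the best result on $\T^2$, and no global well-posedness below $L^2(\T^2)$ was known. By contrast, the KdV equation, which governs solutions independent of $y$, is globally well-posed in $H^{-1}(\T)$ \cite{KT,KV}.

We close the gap between these results and the critical regularity. Let $\cS$ be the set of smooth real functions on $\T^2$ with mean zero in $x$. By \cite{Bo}, every $u_0\in\cS$ generates a unique solution $S(t)u_0$ that is smooth on $\R\times\T^2$. This is the only result on the Cauchy problem that we use.

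\begin{theorem}[large data global well-posedness in the critical space]\label{THM1}
The equation \eqref{KP} is globally well-posed in $X$. More precisely, for every $T>0$, the map $u_0\mapsto S(\cdot)u_0$ extends uniquely from $\cS$ to a continuous map
\[
X\longrightarrow C([-T,T];X).
\]
The extended maps $S(t)$ form a group. If $\cB\subset X$ is compact, then $\{S(t)u_0:u_0\in\cB,\ t\in\R\}$ is precompact in $X$.
\end{theorem}

\begin{theorem}[subcritical regularities]\label{THM2}
Let $-\frac12<s<0$. Then Theorem \ref{THM1} holds with $X$ replaced by $H_0^{s,0}(\T^2)$. Moreover,
\[
\sup_{t\in\R}\|S(t)u_0\|_{H_0^{s,0}}\le C\big(s,\|u_0\|_{H_0^{s,0}}\big).
\]
\end{theorem}

Since $u^2$ is not defined for $s<0$, a solution here is the unique limit of smooth solutions. In particular, it agrees with the solutions of \cite{Bo,HST} when these exist. It also satisfies a reformulation of \eqref{KP} in the sense of distributions; see Remark \ref{REM:eq}. We make no claim about uniqueness in a larger class of weak solutions, or about ill-posedness for $s<-\frac12$.

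The proof has two ingredients.

\smallskip\noindent
{\bf (i) An infinite series that sums to a Cole-Hopf transformation.}
In their work on the quadratic derivative Schr\"odinger equation on the circle, Chung, Guo, Kwon, and Oh \cite{CGKO} found that infinitely many normal form reductions add up to a Cole-Hopf transformation, corrected by a factor built from the spatial mean of the square of the solution. They used the series for estimates at low regularity, and the closed form for global bounds on smooth solutions. See \cite{CCR} for a recent use of infinite normal forms for KdV.

We apply this idea with $y$ as the evolution variable. For each $\ka\in\R$, we solve the forced Burgers equation
\begin{equation}\label{Burgers}
(\dy-2\ka\dx)v=\dx^2v+\dx(v^2)-\dx u
\end{equation}
by an infinite series in $u$. On a compact subset of $X$, the series converges once $|\ka|$ is large. The correction factor in the Cole-Hopf transformation now produces a conserved quantity $\al(\ka;u)=\|v\|_{L^2}^2$ for KP-II. Its quadratic part, integrated in $\ka$, is exactly $\frac\pi2\|u\|_X^2$. For smooth $u$, the closed form defines $\al$ with no smallness assumption and shows that it is \emph{convex} in $u$. Convexity turns a small data estimate into compactness of large orbits.

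\smallskip\noindent
{\bf (ii) Commuting flows.}
Following the method that Killip and Vi\c{s}an \cite{KV} introduced for KdV, we approximate KP-II by flows generated by $\al(\ka;\cdot)$. We measure the error in a new unknown $\rho$, the product of a forward and a backward Cole-Hopf transform, whose equation does not contain $u^2$. A difficulty absent for KdV is that a large parameter $\ka$ gives no gain near the line $\eta=2\ka\xi$ in frequency space. We overcome it by averaging the Hamiltonians in $\ka$.

\smallskip
Much of the algebra is classical. The Lax pair is due to Dryuma \cite{Dr} and Zakharov and Shabat \cite{ZS}, and its Floquet theory was developed in \cite{Kr,FKT}. The equation \eqref{Burgers} is the Miura transformation for KP-II, used in \cite{KM,MT}. Pompili \cite{Po} solved it in $L^3(\R^2)$ for small data in the critical space. The flows generated by $\al$ are the squared eigenfunction symmetries of the KP hierarchy; see \cite{ANP}. The min-max formula behind the convexity is of the type found in \cite{DV}. For Theorem \ref{THM2}, we sum conserved quantities over dyadic scales in the manner of \cite{KVZ}.

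Section \ref{SEC:NF} constructs the series. Section \ref{SEC:CH} identifies its sum and derives the global bounds. We prove Theorem \ref{THM1} in Section \ref{SEC:proof} and Theorem \ref{THM2} in Appendix \ref{SEC:app}.

\section{The infinite iteration}\label{SEC:NF}

All periodic variables carry normalized measure. We write $\av f$ for the average over $\T^2$ and $\|\cdot\|_p$ for the $L^p(\T^2)$-norm. Let $\Pz$ be the mean in $x$, let $\Pn=1-\Pz$, and let $\dx^{-1}f$ be the mean-zero primitive of $\Pn f$. Fourier coefficients in $x$ alone are denoted by $\widetilde f(\xi,y)$.

\subsection{The formal scheme}
Set $D_\ka=\dy-2\ka\dx$. Let $R_\ka$ and $R_\ka^*$ be the Fourier multipliers with symbols
\[
\frac{\mathbf 1_{\xi\ne0}}{\xi^2+i(\eta-2\ka\xi)}
\qquad\text{and}\qquad
\frac{\mathbf 1_{\xi\ne0}}{\xi^2-i(\eta-2\ka\xi)} .
\]
They invert $D_\ka-\dx^2$ and $-D_\ka-\dx^2$ on functions with mean zero in $x$. The denominators never vanish, and they take the place of the modulation function in a normal form reduction.

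Subtracting $-\dx R_\ka u$ from $v$ removes the forcing in \eqref{Burgers} and creates a forcing of degree two in $u$. We remove that term in the same way, and continue. The $n$th step subtracts $\cN_\ka^n(u)$, where
\begin{equation}\label{rec}
\cN^1_\ka(u)=-\dx R_\ka u,\qquad
\cN^n_\ka(u)=\sum_{m=1}^{n-1}\dx R_\ka\big(\cN^m_\ka(u)\,\cN_\ka^{n-m}(u)\big).
\end{equation}
We put $v_\ka=\sum_{n\ge1}\cN^n_\ka(u)$, and define $v_\ka^*$ in the same way with $R^*_\ka$. Formally,
\begin{equation}\label{NF}
v_\ka=\dx R_\ka(v_\ka^2-u),\qquad v_\ka^*=\dx R_\ka^*\big((v^*_\ka)^2-u\big).
\end{equation}

\subsection{Convergence in the critical space}

\begin{lemma}\label{LEM:lin}
The following hold uniformly in $\ka$, for both $R_\ka$ and $R_\ka^*$.
\begin{enumerate}
\item[(i)] There is $C_0$ such that $\|\dx R_\ka f\|_q\le C_0\|f\|_p$ for $(p,q)=(\frac65,2),(\frac32,3),(2,6)$.
\item[(ii)] $\|\dx R_\ka u\|_3\les\|u\|_X$. The left-hand side tends to $0$ as $|\ka|\to\infty$, uniformly on precompact subsets of $X$.
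\item[(iii)] $\|R_\ka u\|_q\les\sqrt q\,\|u\|_X$ and $\|R_\ka f\|_q\les\sqrt q\,\|f\|_{3/2}$ for $2\le q<\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
We treat $R_\ka$; the other case is symmetric. We have
\[
R_\ka f(y)=\int_0^\infty e^{2\ka\tau\dx}e^{\tau\dx^2}\Pn f(y-\tau)\,d\tau ,
\]
where $e^{2\ka\tau\dx}$ is a translation. For $m=0,1$ and $p\le q$, the heat kernel bounds on the circle give
\begin{equation}\label{heat}
\|\dx^me^{\tau\dx^2}\Pn\|_{L^p_x\to L^q_x}\les\tau^{-\frac m2-\frac12(\frac1p-\frac1q)}e^{-\tau/2}.
\end{equation}
In (i) we have $\frac1p-\frac1q=\frac13$. The kernel in $y$ is then $\tau^{-2/3}e^{-\tau/2}$, and the Hardy-Littlewood-Sobolev inequality applies.

For a single frequency $\xi\ne0$, Young's inequality in $y$ gives
\begin{equation}\label{mode}
\|\widetilde{R_\ka u}(\xi)\|_{L^3_y}\les|\xi|^{-\frac53}\|\widetilde u(\xi)\|_{L^2_y},\qquad
\|\widetilde{R_\ka u}(\xi)\|_{L^\infty_y}\les|\xi|^{-1}\|\widetilde u(\xi)\|_{L^2_y}.
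\end{equation}
By the first bound and Minkowski's inequality, $\|\dx R_\ka u\|_{L^3_yH^{1/6}_x}\les\|u\|_X$. Sobolev embedding yields the estimate in (ii). The convergence in (ii) is clear for trigonometric polynomials, and the uniform estimate extends it to precompact sets.

The second bound in \eqref{mode} gives $\|R_\ka u\|_{L^\infty_yH_x^{1/2}}\les\|u\|_X$. The embedding $H^{1/2}(\T)\subset L^q(\T)$ has norm $O(\sqrt q)$, so the first part of (iii) follows. For the second part, use \eqref{heat} with $m=0$ and $p=\frac32$, and Young's inequality in $y$ with $\frac1r=\frac13+\frac1q$. The $r$th power of the kernel is $O(\tau^{-1+\frac{3r}{2q}})$ near $\tau=0$, so its $L^r$-norm is $O(q^{1/r})=O(q^{1/3})$.
\end{proof}

The size of the first term of the series is
\begin{equation}\label{beta}
\beta(\ka;u):=\|\dx R_\ka u\|_2^2=\|\dx R_\ka^* u\|_2^2
=\frac\pi2\sum_{\xi\ne0,\ \eta}\frac{|\widehat u(\xi,\eta)|^2}{|\xi|}\,p_{\xi,\eta}(\ka),
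\end{equation}
where
\[
p_{\xi,\eta}(\ka)=\frac1\pi\,\frac{|\xi|/2}{(\xi/2)^2+(\ka-\frac{\eta}{2\xi})^2}
\]
is a probability density. Hence
\begin{equation}\label{beta2}
\beta(\ka;u)\le\|u\|_X^2,\qquad \int_\R\beta(\ka;u)\,d\ka=\frac\pi2\|u\|_X^2 .
\end{equation}

\begin{lemma}\label{LEM:cpt}
A bounded set $\cB\subset X$ is precompact if and only if
\[
\lim_{K\to\infty}\ \sup_{u\in\cB}\int_{|\ka|>K}\beta(\ka;u)\,d\ka=0 .
\]
\end{lemma}

\begin{proof}
The integrals are continuous functions on $X$ that decrease to $0$, so Dini's theorem gives the necessity. Conversely, $\int_{|\ka|>K}p_{\xi,\eta}\,d\ka\ge\frac12$ whenever $|\xi|\ge2K$ or $|\eta|\ge2K|\xi|$. Only finitely many frequencies satisfy neither condition.
\end{proof}

Set $\delta=1/(16C_0)$ and
\[
\|u\|_{(\ka)}=\max\big\{\|\dx R_\ka u\|_3,\|\dx R^*_\ka u\|_3\big\},\qquad
\cU_\ka=\{u\in X:\|u\|_{(\ka)}<\delta\}.
\]
For $u\in\cU_\ka$, we define
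\begin{equation}\label{rho}
\vt_\ka=\dx^{-1}v_\ka,\qquad\vt_\ka^*=\dx^{-1}v_\ka^*,\qquad
\rho_\ka=\frac{e^{\vt_\ka+\vt^*_\ka}}{\Pz\big[e^{\vt_\ka+\vt^*_\ka}\big]} .
\end{equation}

\begin{proposition}\label{PROP:NF}
\textup{(i)} On $\cU_\ka$, the series for $v_\ka$ and $v^*_\ka$ converge in $L^3$ and solve \eqref{NF}. They define $C^\infty$ maps $\cU_\ka\to L^3$, and each derivative is bounded uniformly in $\ka$. Moreover,
\begin{equation}\label{equiv}
\|v_\ka\|_3,\ \|v_\ka^*\|_3\le2\|u\|_{(\ka)},\qquad
\tfrac14\beta(\ka;u)\le\|v_\ka\|_2^2\le4\beta(\ka;u).
\end{equation}

\noindent
\textup{(ii)} For $p<\infty$, the functions $e^{\pm\vt_\ka}$, $e^{\pm\vt_\ka^*}$, and $\rho_\ka^{\pm1}$ depend continuously on $u\in\cU_\ka$ in $L^p$. Their norms are at most $C(p,\|u\|_X)$.

\noindent
\textup{(iii)} A precompact set $\cB\subset X$ lies in $\cU_\ka$ for all large $|\ka|$. As $|\ka|\to\infty$, we have $v_\ka,v_\ka^*\to0$ in $L^3$, and the functions in \textup{(ii)} tend to $1$ in $L^p$, uniformly on $\cB$.
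\end{proposition}

\begin{proof}
By \eqref{rec}, $\cN^n_\ka$ is a sum of $n$-linear forms indexed by binary trees with $n$ leaves. There are at most $4^{n-1}$ such trees. By Lemma \ref{LEM:lin}\,(i) with $(p,q)=(\frac32,3)$, each form is bounded in $L^3$ by $C_0^{n-1}\prod_i\|u_i\|_{(\ka)}$. Since $4C_0\delta=\frac14$, the series and all differentiated series converge uniformly on $\cU_\ka$. This gives \eqref{NF} and the first bound in \eqref{equiv}. The second bound follows from
\[
\|v_\ka+\dx R_\ka u\|_2\le C_0\|v_\ka^2\|_{6/5}\le C_0\|v_\ka\|_3\|v_\ka\|_2\le\tfrac18\|v_\ka\|_2 .
\]

Since $\vt_\ka=R_\ka(v_\ka^2-u)$, Lemma \ref{LEM:lin}\,(iii) gives $\|\vt_\ka\|_q\les\sqrt q\,(1+\|u\|_X)$, and likewise for $\vt_\ka^*$. Expanding the exponential, we obtain the bounds on $e^{\pm\vt_\ka}$ and $e^{\pm\vt_\ka^*}$. The denominator in \eqref{rho} is at least $1$ by Jensen's inequality, so the bounds on $\rho_\ka^{\pm1}$ follow.

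By interpolation, convergence of $v_\ka$ in $L^3$ implies convergence of $\vt_\ka$ in every $L^q$, $q<\infty$, as long as $u$ stays bounded in $X$. Together with $|e^a-e^b|\le|a-b|(e^a+e^b)$, this proves the continuity in (ii). Together with Lemma \ref{LEM:lin}\,(ii), it proves (iii).
\end{proof}

\section{Global control of smooth solutions}\label{SEC:CH}

\subsection{Cole-Hopf transformation}
For $u\in\cS$ and $\ka\in\R$, consider the parabolic operator and its transpose
\[
\cL_\ka=D_\ka-\dx^2+u,\qquad \cL_\ka^*=-D_\ka-\dx^2+u .
\]
Let $M_\ka$ be the period map of $\cL_\ka\phi=0$, which sends $\phi|_{y=0}$ to $\phi|_{y=\ell}$. It is compact and strongly positive on $C(\T)$. By the Krein-Rutman theorem (see \cite{He}), its spectral radius is an algebraically simple eigenvalue with a positive eigenfunction, and no other eigenvalue has a positive eigenfunction. Write this radius as $e^{\ell\al(\ka;u)}$. There are then smooth positive functions $\phi_\ka,\phi_\ka^*$ on $\T^2$ with
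\begin{equation}\label{eig}
(\cL_\ka+\al)\phi_\ka=0,\qquad(\cL_\ka^*+\al)\phi_\ka^*=0 .
\end{equation}
The two eigenvalues agree, as one sees by pairing the equations. These functions span the kernels of the two operators on $\T^2$. By simplicity, $\al$ and suitably normalized $\phi_\ka,\phi_\ka^*$ vary smoothly along smooth families in $\cS$. We write $d$ for directional derivatives in $u$.

The function $\theta=\log\phi_\ka$ satisfies
\begin{equation}\label{HJ}
D_\ka\theta=\theta_{xx}+\theta_x^2-u-\al ,
\end{equation}
so $\theta_x$ solves \eqref{Burgers}. Conversely, let $u\in\cS\cap\cU_\ka$. The map $u\mapsto v_\ka$ is smooth and commutes with translations, so all derivatives of $v_\ka$ lie in $L^3$ and $v_\ka$ is smooth. By \eqref{NF}, the function
\begin{equation}\label{CH}
\exp\Big(\dx^{-1}v_\ka+\int_0^y\big(\Pz[v_\ka^2]-\av{v_\ka^2}\big)\,dy'\Big)
\end{equation}
is a positive periodic eigenfunction of $\cL_\ka$, and hence a multiple of $\phi_\ka$. This is the corrected Cole-Hopf transformation of \cite{CGKO}, in the variable $y$. The same reasoning applies to $v^*_\ka$.

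The mean $\Pz[\phi_\ka\phi^*_\ka]$ is independent of $y$ by \eqref{eig}, and we normalize it to be $1$. For \emph{every} $u\in\cS$ and $\ka\in\R$, we may thus set
\[
v_\ka=\dx\log\phi_\ka,\qquad v_\ka^*=\dx\log\phi^*_\ka,\qquad\rho_\ka=\phi_\ka\phi_\ka^*,\qquad j_\ka=\rho_\ka(v_\ka-v_\ka^*),
\]
in agreement with Section \ref{SEC:NF} when $u\in\cU_\ka$.

\begin{lemma}\label{LEM:id}
Let $u,h\in\cS$. Omitting the index $\ka$ from $v,v^*,\rho,j$, we have
\begin{gather}
\al=\|v\|_2^2=\|v^*\|_2^2,\qquad d\al[h]=-\av{\rho h},\label{id1}\\
\rho_x=\rho(v+v^*),\qquad D_\ka\rho=j_x,\label{id2}\\
D_\ka j=\rho_{xxx}-4(\rho vv^*)_x-2u_x\rho,\label{id3}\\
\rho-1=-2\dx R_\ka(\rho v^*).\label{id4}
\end{gather}
If also $u\in\cU_\ka$, then
\begin{equation}\label{id5}
\|\rho-1\|_6\les\al^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Averaging \eqref{HJ} and its analogue for $\log\phi^*$ gives the first part of \eqref{id1}. Differentiating \eqref{eig} in $u$ gives
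\begin{equation}\label{dphi}
(\cL_\ka+\al)\,d\phi[h]=-(h+d\al[h])\phi .
\end{equation}
Pairing with $\phi^*$ yields the second part.

Since $j=\phi_x\phi^*-\phi\phi_x^*$, the equations \eqref{eig} give $D_\ka\rho=\phi_{xx}\phi^*-\phi\phi^*_{xx}=j_x$ and
\[
D_\ka j=\phi_{xxx}\phi^*+\phi\phi^*_{xxx}-(\phi_x\phi^*_x)_x-2u_x\rho .
\]
These are \eqref{id2} and \eqref{id3}. By \eqref{id2}, $(D_\ka-\dx^2)\rho=-2(\rho v^*)_x$, which is \eqref{id4} because $\Pz\rho=1$. Finally, Lemma \ref{LEM:lin}\,(i) gives
\[
\|\rho-1\|_6\le2C_0\|v^*\|_2+2C_0\|v^*\|_3\|\rho-1\|_6 ,
\]
and $2C_0\|v^*\|_3\le\frac14$ on $\cU_\ka$.
\end{proof}

\begin{lemma}\label{LEM:inj}
The map $u\mapsto\rho_\ka$ is injective on $\cU_\ka$.
\end{lemma}

\begin{proof}
By density and Proposition \ref{PROP:NF}, the identities \eqref{id2} hold on $\cU_\ka$ in the sense of distributions. Suppose that $u^{(1)}$ and $u^{(2)}$ have the same $\rho$, and put $m=v^{(1)}-v^{(2)}$. The first identity shows that $v^{*(1)}-v^{*(2)}=-m$. The second then gives $\dx(\rho m)=0$, so $m=c(y)/\rho$. Since $\Pz m=0$ and $\rho>0$, we get $m=0$. Now \eqref{NF} yields $u^{(1)}=u^{(2)}$.
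\end{proof}

\subsection{Convexity and compactness}

\begin{lemma}\label{LEM:convex}
The function $(\ka,u)\mapsto\ka^2+\al(\ka;u)$ is convex on $\R\times\cS$. Consequently,
\begin{equation}\label{lower}
\beta(\ka;u)\les(1+\|u\|_X)\,\al(\ka;u)\qquad\text{for all }\ka\in\R,\ u\in\cS .
\end{equation}
\end{lemma}

\begin{proof}
For smooth real $\sigma$ on $\T^2$, put $F(\ka,u,\sigma)=\sigma_{xx}+(\sigma_x+\ka)^2-\sigma_y-u$. By \eqref{HJ}, $F(\ka,u,\theta)$ is the constant $\ka^2+\al$. At a minimum point of $\sigma-\theta$, we have $F(\ka,u,\sigma)\ge F(\ka,u,\theta)$. Thus
\[
\ka^2+\al(\ka;u)=\min_\sigma\max_{\T^2}F(\ka,u,\sigma).
\]
Since $F$ is jointly convex in its three arguments, the first claim follows.

Let $\varepsilon=c/(1+\|u\|_X)$. If $c\in(0,1)$ is small, then $\varepsilon u\in\cU_\ka$ for every $\ka$, by Lemma \ref{LEM:lin}\,(ii). Using \eqref{equiv}, convexity, and $\al(\ka;0)=0$, we obtain
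\[
\tfrac14\varepsilon^2\beta(\ka;u)\le\al(\ka;\varepsilon u)\le\varepsilon\,\al(\ka;u).\qedhere
\]
\end{proof}

\begin{proposition}\label{PROP:cpt}
Let $\cB\subset\cS$ be precompact in $X$. Then
\[
\cI=\cI(\cB)=\big\{u\in\cS:\ \al(\cdot\,;u)=\al(\cdot\,;u_0)\text{ for some }u_0\in\cB\big\}
\]
is precompact in $X$, and
\begin{equation}\label{tail}
\lim_{K\to\infty}\ \sup_{u\in\cI}\int_{|\ka|>K}\al(\ka;u)\,d\ka=0 .
\end{equation}
\end{proposition}

\begin{proof}
Choose $K_0$ such that $\cB\subset\cU_\ka$ for $|\ka|\ge K_0$, and let $u_0\in\cB$. For such $\ka$, we have $\al(\ka;u_0)\le4\beta(\ka;u_0)$. Hence Lemma \ref{LEM:cpt} gives \eqref{tail}. For $|\ka|\le K_0$, convexity in $\ka$ and \eqref{beta2} give
\[
\al(\ka;u_0)\le K_0^2+\max_\pm\al(\pm K_0;u_0)\le K_0^2+4\|u_0\|_X^2 .
\]
Therefore $\int_\R\al\,d\ka$ is bounded on $\cI$. Integrating \eqref{lower} in $\ka$, we find that $\|u\|_X^2\le C(\cB)(1+\|u\|_X)$ on $\cI$, so $\cI$ is bounded. Precompactness now follows from \eqref{lower}, \eqref{tail}, and Lemma \ref{LEM:cpt}.
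\end{proof}

\subsection{Evolution of the new unknown}
Write \eqref{KP} as $\dt u=V(u)$. We also use the vector field in a moving frame,
\[
V^\ka(u):=-u_{xxx}-3\dx^{-1}D_\ka^2u+6uu_x=V(u)+12\ka u_y-12\ka^2u_x .
\]
Since $u\mapsto\rho_\ka$ commutes with translations, $d\rho_\ka[u_x]=\dx\rho_\ka$ and $d\rho_\ka[u_y]=\dy\rho_\ka$.

\begin{lemma}\label{LEM:KP}
For every $\ka$, smooth solutions of \eqref{KP} conserve $\al(\ka;\cdot)$. Moreover, for $u\in\cS$ and $\rho=\rho_\ka$,
\begin{gather}
\dx\,d\rho[V(u)]=dV[\rho_x],\label{comm}\\
d\rho[V^\ka(u)]=-4\dx J,\qquad J:=\rho_{xx}-3\rho vv^*-\tfrac32u\rho .\label{J}
\end{gather}
\end{lemma}

\begin{proof}
Let $\cP=-4\dx^3+6u\dx+3u_x+3(\dx^{-1}u_y)$ and $\cP_\ka=e^{-\ka x}\cP e^{\ka x}$. Expanding the commutator gives the Lax identity $V(u)=[\cP,\cL_0]$. Conjugating by $e^{\ka x+\ka^2y}$, we get
\begin{equation}\label{Lax}
V(u)=[\cP_\ka,\cL_\ka].
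\end{equation}
By \eqref{eig}, $\av{\rho V(u)}=\av{\phi^*[\cP_\ka,\cL_\ka+\al]\phi}=0$. In view of \eqref{id1}, $\al$ is conserved.

We differentiate the identity $\av{\rho V(u)}=0$ in a direction $h\in\cS$. The derivative $d\rho$ is symmetric, being minus the Hessian of $\al$. Hence $\av{h\,d\rho[V(u)]}=-\av{\rho\,dV[h]}$, where $dV[h]=-h_{xxx}-3\dx^{-1}h_{yy}+6(uh)_x$. As $\Pz d\rho=0$, this means
\[
d\rho[V(u)]=-\rho_{xxx}-3\dx^{-1}\rho_{yy}+6\Pn(u\rho_x).
\]
Applying $\dx$ gives \eqref{comm}. For $V^\ka$, the same formula holds with $\rho_{yy}$ replaced by $D_\ka^2\rho$. By \eqref{id2}, $\dx^{-1}D_\ka^2\rho=\Pn D_\ka j$, and inserting \eqref{id3} gives \eqref{J}.
\end{proof}

\begin{lemma}\label{LEM:sq}
Let $u\in\cS$ and $\ka=\ld+z$ with $z>0$. Put
\begin{equation}\label{AB}
A=\phi_\ld\phi_\ka^*,\qquad B=\phi_\ka\phi_\ld^*,\qquad a=z(z-\dx)^{-1}A,\qquad b=z(z+\dx)^{-1}B .
\end{equation}
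Then
\begin{equation}\label{sq}
\av{\rho_\ld\,\dx\rho_\ka}=0,\qquad d\rho_\ld[\dx\rho_\ka]=-\frac1{2z^2}\dx(ab).
\end{equation}
By antisymmetry, the first identity holds for all real $\ka$ and $\ld$.
\end{lemma}

\begin{proof}
Let $e_\ka=\exp\big(\ka x+(\ka^2+\al(\ka))y\big)$. The functions $\psi_\ka=e_\ka\phi_\ka$ and $\psi_\ka^*=e_\ka^{-1}\phi_\ka^*$ satisfy $\cL_0\psi_\ka=0$ and $\cL_0^*\psi_\ka^*=0$ on $\R^2$. Define
\[
\Omega=-\int_x^\infty\psi_\ld\psi_\ka^*\,dx'=-\frac{e_\ld}{e_\ka}\frac az,\qquad
\Omega'=\int_{-\infty}^x\psi_\ka\psi_\ld^*\,dx'=\frac{e_\ka}{e_\ld}\frac bz .
\]
For any solutions of $\cL_0\psi=0$ and $\cL_0^*\psi^*=0$, we have $\dy(\psi\psi^*)=\dx(\psi_x\psi^*-\psi\psi^*_x)$. Therefore
\[
(\dy-\dx^2)\Omega=-2\psi_\ld\dx\psi_\ka^*,\qquad(-\dy-\dx^2)\Omega'=-2\psi_\ld^*\dx\psi_\ka .
\]
With $h=\dx\rho_\ka$, the product rule gives $\cL_0(\psi_\ka\Omega)=-2h\psi_\ld$ and $\cL_0^*(\psi_\ka^*\Omega')=-2h\psi_\ld^*$. In terms of the periodic functions $\chi=-\frac1{2z}\phi_\ka a$ and $\chi^*=\frac1{2z}\phi_\ka^*b$, this reads
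\[
(\cL_\ld+\al(\ld))\chi=-h\phi_\ld,\qquad(\cL^*_\ld+\al(\ld))\chi^*=-h\phi^*_\ld .
\]
Pairing the first equation with $\phi^*_\ld$ gives $\av{\rho_\ld h}=0$, so $d\al(\ld)[h]=0$.

By \eqref{dphi} and its transpose, $d\phi_\ld[h]-\chi$ and $d\phi^*_\ld[h]-\chi^*$ are now constant multiples of $\phi_\ld$ and $\phi_\ld^*$. Since $A=a-a_x/z$ and $B=b+b_x/z$, there is a constant $c$ such that
\[
d\rho_\ld[h]=\frac{Ab-aB}{2z}+c\rho_\ld=-\frac1{2z^2}\dx(ab)+c\rho_\ld .
\]
Taking the average shows that $c=0$.
\end{proof}

\section{Proof of Theorem \ref{THM1}}\label{SEC:proof}

Fix a set $\cB\subset\cS$ that is precompact in $X$, and let $\cI=\cI(\cB)$. This set is precompact, and it is invariant under translations and under $S(t)$. By Lemma \ref{LEM:lin}\,(ii), we can fix $\ld>0$ such that $\|u\|_{(\ka)}\le\delta/2$ for all $u\in\overline\cI$ and $\ka\ge\ld$. The set
\[
\cU=\Big\{u\in X:\ \sup_{\ka\ge\ld}\|u\|_{(\ka)}<\delta\Big\}
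\]
is open and convex, and it contains a ball of fixed radius around each point of $\cI$. In this section, $\rho,j,v,v^*,\vt,J$, and $D$ without an index refer to the parameter $\ld$.

For $K\ge1$, define on $\cU$
\[
H_K(u)=\frac8K\int_K^{2K}z^4\|v_{\ld+z}\|_2^2\,dz,\qquad F_K=-\dx\nabla H_K .
\]
The gradient lies in $X^*=H_0^{\frac12,0}$, which $\dx$ maps isometrically onto $X$. By Proposition \ref{PROP:NF}\,(i), $F_K:\cU\to X$ is smooth, bounded, and Lipschitz. For smooth $u$, \eqref{id1} gives $F_K(u)=\frac8K\int_K^{2K}z^4\dx\rho_{\ld+z}\,dz$. Our approximation of $V$ is
\begin{equation}\label{VK}
V_K(u)=F_K(u)+\frac4K\int_K^{2K}\big(z^2u_x+zDu\big)\,dz-12\ld u_y+12\ld^2u_x .
\end{equation}
It differs from $F_K$ by the generator of a translation.

\begin{proposition}\label{PROP:main}
For every real $f\in C^\infty(\T^2)$,
\[
\lim_{K\to\infty}\ \sup_{u\in\cI}\big|\av{f\,d\rho[V(u)-V_K(u)]}\big|=0 .
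\]
\end{proposition}

\begin{proof}
Write $\ka=\ld+z$, $\al=\al(\ka;u)$, and $r=\rho_\ka-1$. By \eqref{J}, \eqref{sq}, and $D\rho=j_x$,
\[
d\rho[V(u)-V_K(u)]=\frac4K\int_K^{2K}\dx(J_z-J)\,dz,\qquad J_z:=z^2(ab-\rho)-zj .
\]
It thus suffices to show that, for every smooth $f$,
\begin{equation}\label{goal}
\frac1K\int_K^{2K}\big|\av{f(J_z-J)}\big|\,dz\longrightarrow0\qquad\text{uniformly on }\cI .
\end{equation}

From $A=a-a_x/z$ and $B=b+b_x/z$, we obtain
\begin{align*}
z^2ab&=z^2AB+z(a_xb-ab_x)+a_xb_x,\\
z(a_xb-ab_x)&=z(A_xB-AB_x)+a_{xx}B+Ab_{xx}-2a_xb_x .
\end{align*}
Also $AB=\rho\rho_\ka$ and $A_xB-AB_x=\rho_\ka j-\rho j_\ka$. Hence
\begin{equation}\label{Jz}
J_z=z^2\rho r-z\rho j_\ka+zjr+T_z,\qquad T_z:=a_{xx}B+Ab_{xx}-a_xb_x .
\end{equation}
We show that, on average in $z$, the four terms tend to $-\frac12u\rho$, $-u\rho$, $0$, and $\rho_{xx}-3\rho vv^*$. Their sum is $J$. By \eqref{tail},
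\[
\varepsilon_K:=\sup_{u\in\cI}\int_K^{2K}\al(\ld+z;u)\,dz\longrightarrow0 .
\]

\smallskip\noindent
{\bf Part 1: two estimates.}
Let $g$ be smooth and independent of $z$, and set
\[
\|g\|_Y=\|g\|_6+\|g_x\|_2+\|\dx^{-1}Dg\|_2 .
\]
We claim that
\begin{align}
\frac1K\int_K^{2K}\big|z\av{j_\ka g}-\av{ug}\big|\,dz&\les(\varepsilon_K^{1/2}+\varepsilon_K)\|g\|_Y,\label{est1}\\
\frac1K\int_K^{2K}z\,|\av{rg}|\,dz&\les(\varepsilon_K^{1/2}+\varepsilon_K)\|g\|_2.\label{est2}
\end{align}

Since $D_\ka=D-2z\dx$, the equations \eqref{NF} can be written as
\begin{align*}
2zv_\ka&=u+\dx^{-1}Dv_\ka-\dx v_\ka-\Pn(v_\ka^2),\\
-2zv^*_\ka&=u-\dx^{-1}Dv^*_\ka-\dx v^*_\ka-\Pn\big((v^*_\ka)^2\big).
\end{align*}
We pair these with $g$ and move the operators onto $g$. As $\|v_\ka\|_2=\al^{1/2}$ and $\|v_\ka^2\|_{6/5}\le\|v_\ka\|_2\|v_\ka\|_3\les\al^{1/2}$, with the same bounds for $v^*_\ka$, we get
\[
\big|z\av{(v_\ka-v_\ka^*)g}-\av{ug}\big|\les\al^{1/2}\|g\|_Y .
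\]
The remaining part of $j_\ka$ is $r(v_\ka-v_\ka^*)$, whose $L^{3/2}$-norm is $O(\al)$ by \eqref{id5}. The integrand in \eqref{est1} is therefore $O\big((\al^{1/2}+z\al)\|g\|_Y\big)$, and \eqref{est1} follows.

For \eqref{est2}, use \eqref{id4} in the form $r=-2\dx R_\ka v_\ka^*-2\dx R_\ka(rv_\ka^*)$. By Lemma \ref{LEM:lin}\,(i) and \eqref{id5}, the second term is $O(\al)$ in $L^3$. In the first term, we move $\dx R_\ka$ onto $g$. This gives
\[
|\av{rg}|\les\al^{1/2}\,\beta(\ka;\Pn g)^{1/2}+\al\|g\|_2 .
\]
Now $z/K\le2$, and $\int_\R\beta(\ka;\Pn g)\,d\ka\le\frac\pi2\|g\|_2^2$ by \eqref{beta2}. The Cauchy-Schwarz inequality in $z$ yields \eqref{est2}. This step is the reason for averaging the Hamiltonians.

\smallskip\noindent
{\bf Part 2: the first three terms.}
Take $g=f\rho$. By Proposition \ref{PROP:NF}, $\|\rho\|_6$, $\|\rho_x\|_2$, and $\|j\|_2$ are bounded on $\cI$. Since
\[
Dg=(fj)_x+\rho Df-f_xj,
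\]
both $\|g\|_Y$ and $\|\Pn g\|_Y$ are bounded on $\cI$. The second term in \eqref{Jz} is then handled by \eqref{est1}. The third is handled by \eqref{est2}, applied to $fj$.

For the first term, $D_\ka\rho_\ka=\dx j_\ka$ and $\Pz r=0$ give $2zr=\dx^{-1}Dr-\Pn j_\ka$. As $\av{ug}=\av{u\,\Pn g}$, it follows that
\[
z^2\av{rg}+\tfrac12\av{ug}=\tfrac z2\av{r\,\dx^{-1}Dg}-\tfrac12\big(z\av{j_\ka\Pn g}-\av{u\,\Pn g}\big).
\]
Both terms on the right tend to zero on average, by \eqref{est2} and \eqref{est1}.

\smallskip\noindent
{\bf Part 3: the last term.}
Replacing $(A,B)$ by $(cA,B/c)$, with $c=c(y)>0$, does not change $T_z$. We may therefore take
\[
A=\Phi e^{\vt^*_\ka},\qquad B=\Phi^*\rho_\ka e^{-\vt_\ka^*},\qquad\text{where}\quad\Phi=e^{\vt},\quad\Phi^*=\rho e^{-\vt}.
\]
Then $A_x=A(v+v_\ka^*)$ and $B_x=B(v^*+v_\ka)$, while $\Phi_x=\Phi v$ and $\Phi^*_x=\Phi^*v^*$. By Proposition \ref{PROP:NF}, as $z\to\infty$,
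\[
(A,B)\to(\Phi,\Phi^*)\ \text{ in }L^6,\qquad(A_x,B_x)\to(\Phi_x,\Phi_x^*)\ \text{ in }L^2,
\]
uniformly on $\cI$.

The functions $\Phi_x$ and $\Phi^*_x$ depend continuously on $u\in\overline\cI$ in $L^2$, so they range over a precompact set. The operators $z(z\mp\dx)^{-1}$ are contractions on $L^2$ and converge strongly to the identity. Hence $(a_x,b_x)\to(\Phi_x,\Phi^*_x)$ in $L^2$, uniformly on $\cI$. Consequently,
\[
\av{fT_z}=-\av{a_x(fB)_x}-\av{b_x(fA)_x}-\av{fa_xb_x}
\]
converges uniformly on $\cI$ to
\[
\av{f(\Phi_{xx}\Phi^*+\Phi\Phi^*_{xx}-\Phi_x\Phi_x^*)}=\av{f(\rho_{xx}-3\rho vv^*)} .
\]
This proves \eqref{goal}.
\end{proof}

\begin{lemma}\label{LEM:flow}
The equation $\dt u=V_K(u)$ defines a global flow $S_K(t)$ on $\cI$, with smooth trajectories. It commutes with $S$, and
\begin{equation}\label{Lip}
\|S_K(t)u-S_K(t)u'\|_X\le e^{C_K|t|}\|u-u'\|_X,\qquad u,u'\in\cI .
\end{equation}
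\end{lemma}

\begin{proof}
Translations are isometries that preserve $\cI$ and commute with $S$ and $F_K$. It is thus enough to treat the flow $\Psi(t)$ of $F_K$. This is a smooth local flow on the open subset $\cU$ of $X$.

Let $u\in\cI$. The translates of $u$ depend smoothly on the translation parameter in $X$, and $\Psi$ commutes with translations. Hence $\Psi(t)u$ is smooth in $(t,x,y)$. By \eqref{id1} and the first identity in \eqref{sq}, every $\al(\ka;\cdot)$ is conserved, so the trajectory stays in $\cI$. The local existence time is uniform on $\cI$, so the flow is global there. Gronwall's inequality gives \eqref{Lip}.

By \eqref{comm}, we have $dV[F_K]=dF_K[V]$ on $\cI$. Thus $\tau\mapsto V(\Psi(\tau)u)$ solves the linearization of the $F_K$-flow, and so $V(\Psi(\tau)u)=d\Psi(\tau)[V(u)]$. It follows that $t\mapsto\Psi(\tau)S(t)u$ is a smooth solution of \eqref{KP}. By uniqueness of smooth solutions, it equals $S(t)\Psi(\tau)u$.
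\end{proof}

\begin{proof}[Proof of Theorem \ref{THM1}]
Fix $T>0$, and put $\Xi_K(t)=S_K(-t)S(t)$ on $\cI$. Since the flows commute, $w(t)=\Xi_K(t)u$ solves $\dt w=V(w)-V_K(w)$ and stays in $\cI$. Proposition \ref{PROP:main} gives, for every smooth $f$,
\begin{equation}\label{weak}
\lim_{K\to\infty}\ \sup_{u\in\cI,\ |t|\le T}\big|\av{f\big(\rho(\Xi_K(t)u)-\rho(u)\big)}\big|=0 .
\end{equation}
We deduce that
\begin{equation}\label{strong}
\omega_K:=\sup_{u\in\cI,\ |t|\le T}\|\Xi_K(t)u-u\|_X\longrightarrow0 .
\end{equation}
Indeed, suppose not. By precompactness, there are $K_n\to\infty$, $|t_n|\le T$, and $u_n\in\cI$ such that $u_n$ and $\Xi_{K_n}(t_n)u_n$ converge to two different points of $\overline\cI\subset\cU_\ld$. By \eqref{weak} and the continuity of $\rho$, these points have the same image under $\rho$. This contradicts Lemma \ref{LEM:inj}.

Since $S(t)u=\Xi_K(t)S_K(t)u$, we obtain from \eqref{strong} and \eqref{Lip} that
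\[
\sup_{|t|\le T}\|S(t)u-S(t)u'\|_X\le2\omega_K+e^{C_KT}\|u-u'\|_X,\qquad u,u'\in\cI .
\]
Thus the solution map is uniformly continuous on every subset of $\cS$ that is precompact in $X$.

If $u_n\in\cS$ and $u_n\to u_0$ in $X$, then $S(\cdot)u_n$ is therefore a Cauchy sequence in $C([-T,T];X)$. Interlacing two sequences shows that the limit depends only on $u_0$. This defines the extension.

Now let $u_n\to u_0$ in $X$ with $u_n\in X$. Choose $u_n'\in\cS$ within $1/n$ of $u_n$, such that $S(\cdot)u_n'$ is within $1/n$ of $S(\cdot)u_n$ on $[-T,T]$. Since $S(\cdot)u_n'\to S(\cdot)u_0$, the extension is continuous. Its uniqueness and the group property follow by density.

Finally, the Fourier truncations of the elements of a compact set form a precompact set $\cB'\subset\cS$. The orbits of the compact set lie in $\overline{\cI(\cB')}$, which is compact by Proposition \ref{PROP:cpt}.
\end{proof}

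\begin{remark}\label{REM:eq}
Each term of $J$ in \eqref{J} is a continuous map from $\cU_\ld$ to the distributions. For $u\rho$, this is because $\rho\in L^2_yH^1_x$. Hence every solution in Theorem \ref{THM1} satisfies, for all sufficiently large $\ld$,
\[
\dt\rho+12\ld\rho_y-12\ld^2\rho_x+4\rho_{xxx}=\dx\big(12\rho vv^*+6u\rho\big)
\]
in the sense of distributions. By Lemma \ref{LEM:inj}, $\rho(t)$ determines $u(t)$.
\end{remark}

\appendix

\section{Subcritical regularities}\label{SEC:app}

Here we prove Theorem \ref{THM2}. The bounds of Section \ref{SEC:CH} do not distinguish large $|\xi|$ from large $|\eta/\xi|$, so we need further conserved quantities. We obtain them from a matrix Riccati equation, which follows $2N+1$ solutions of $\cL_\ka\phi=0$ at once.

Fix $-\frac12<s<0$; implicit constants may depend on $s$. For an integer $N\ge2$, set $\gamma_N=N^{-s-\frac12}(\log N)^{\frac12}$ and
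\[
\|u\|_{s,N}^2=\sum_{\xi,\eta}(N+|\xi|)^{2s}|\widehat u(\xi,\eta)|^2,\qquad
Q_N(u)=\sum_{\xi\ne0,\ \eta}\min\Big(1,\frac{2N+1}{|\xi|}\Big)|\widehat u(\xi,\eta)|^2 .
\]

\begin{proposition}\label{PROP:AN}
There is $c_s>0$ with the following property. For $u\in\cS$ with $\mu:=\gamma_N\|u\|_{s,N}\le c_s$, one can define a quantity $\mathcal A_N(u)$ such that
\[
Q_N(u)\le\mathcal A_N(u)\le2Q_N(u).
\]
It is constant along a smooth solution of \eqref{KP} on any time interval where $\mu\le c_s$.
\end{proposition}

\begin{proof}
{\bf Part 1: the Riccati equation.}
We view operators on $L^2(\T)$ as matrices in the basis $e^{ipx}$. Let $\Pi$ be the projection onto $|p|\le N$, let $\Pi^\perp=1-\Pi$, and put $H=-\dx^2-2\ka\dx$ and $U=\Pi^\perp u\Pi$. We look for an $\ell$-periodic $Z(y)=\Pi^\perp Z(y)\Pi$ such that
\begin{equation}\label{Ric}
\dy Z+[H,Z]=-U+\cG(Z),\qquad\cG(Z)=-\Pi^\perp uZ+Zu\Pi+ZuZ .
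\end{equation}
For such $Z$, the function $\phi=f+Zf$ solves $\cL_\ka\phi=0$ whenever $f=\Pi f$ solves
\begin{equation}\label{red}
\dy f=-(H+\Pi u\Pi+\Pi uZ)f .
\end{equation}

Let $\cD$ be the diagonal matrix with entries $d_p=|p^2-(N+\frac12)^2|\ge1$. For $|p|\le N<|q|$, put $\Delta_{qp}=q^2-p^2=d_q+d_p$; powers of $\Delta$ act entry by entry. The inverse of the left-hand side of \eqref{Ric} is
\[
(\cR_\ka G)_{qp}(y)=\int_0^\infty e^{-\tau\Delta_{qp}+2i\ka(q-p)\tau}G_{qp}(y-\tau)\,d\tau .
\]
With $\HS$ denoting the Hilbert-Schmidt norm, define
\begin{align*}
\|Z\|_E&=\|Z\|_{L^\infty_y\HS}+\|\Delta^{\frac12}Z\|_{L^2_y\HS},\\
\|G\|_{E'}&=\inf_{G=G_1+G_2}\big(\|G_1\|_{L^1_y\HS}+\|\Delta^{-\frac12}G_2\|_{L^2_y\HS}\big).
\end{align*}
Young's inequality for each entry, followed by Minkowski's inequality, gives
\begin{equation}\label{RE}
\|\cR_\ka G\|_E\les\|G\|_{E'} .
\end{equation}

Split the matrix of multiplication by $u$ as $u^++u^-$, where $u^+$ contains the entries in row $q$ and column $p$ with $|q|>|p|$. Since $d_q\ge\big||q|-N-\frac12\big|\,(N+|q|)$,
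\begin{equation}\label{upm}
\begin{aligned}
\|\cD^{-\frac12}u^+\|^2_{L^2_y\HS}+\|u^-\cD^{-\frac12}\|^2_{L^2_y\HS}
&\les\sum_q\frac1{d_q}\sum_{|\xi|\le2|q|}\|\widetilde u(\xi)\|_{L^2_y}^2\\
&\les\|u\|_{s,N}^2\sum_q\frac{(N+|q|)^{-2s-1}}{\big||q|-N-\frac12\big|}\les\mu^2 .
\end{aligned}
\end{equation}
In particular, $\|U\|_{E'}\les\mu$. To estimate $\cG(Z)$, we place the products
\[
u^-Z=(u^-\cD^{-\frac12})(\cD^{\frac12}Z),\qquad Zu^+=(Z\cD^{\frac12})(\cD^{-\frac12}u^+),\qquad ZuZ=Z(u^-Z)
\]
in $L^1_y\HS$. For the other two terms, we place $(\cD^{-\frac12}u^+)Z$ and $Z(u^-\cD^{-\frac12})$ in $L^2_y\HS$. Since $d_q,d_p\le\Delta_{qp}$, this yields
\begin{equation}\label{GE}
\|\cG(Z)\|_{E'}\les\mu(1+\|Z\|_E)\|Z\|_E,
\end{equation}
together with the corresponding estimate for differences. If $c_s$ is small, the contraction principle gives a solution $Z=Z_\ka$ of \eqref{Ric} with $\|Z_\ka\|_E\les\mu$. It is measurable in $\ka$ and continuous in $u$.

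\smallskip\noindent
{\bf Part 2: conservation.}
Let $(\cdot,\cdot)$ be the inner product of $L^2_y\HS$, and set
\[
\Lambda(\ka;u)=-\operatorname{Re}\,(Z_\ka,U).
\]
The graph of $Z_\ka(0)$ is invariant under the period map $M_\ka$. We apply Liouville's formula to \eqref{red}, noting that $\tr(\Pi u\Pi)=0$ and $\Pi u\Pi^\perp=U^*$. The determinant of $M_\ka$ on this graph therefore has modulus
\[
\exp\Big(\ell\Lambda(\ka;u)-\ell\sum_{|p|\le N}p^2\Big).
\]
This determinant is a product of $2N+1$ nonzero eigenvalues of $M_\ka$.

Let $u$ be a smooth solution of \eqref{KP}. If $\cL_\ka\phi=0$ for all $t$, then \eqref{Lax} gives $\cL_\ka(\dt\phi-\cP_\ka\phi)=0$. Hence $\dt M_\ka=[\cP_\ka|_{y=0},M_\ka]$. As $M_\ka$ has a smooth kernel, all the traces $\tr M_\ka^n$ are independent of $t$. The same is then true of the Fredholm determinant and of the nonzero spectrum. The continuous function $t\mapsto\Lambda(\ka;u(t))$ thus takes values in a countable set, so it is constant.

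\smallskip\noindent
{\bf Part 3: integration in $\ka$.}
By \eqref{Ric},
\begin{equation}\label{Lam}
\Lambda(\ka;u)=\operatorname{Re}\,(\cR_\ka U,U)-\operatorname{Re}\,(\cG(Z_\ka),\cR^*_\ka U).
\end{equation}
The first term equals
\[
\|\Delta^{\frac12}\cR_\ka U\|_{L^2_y\HS}^2=\sum_{|p|\le N<|q|}\ \sum_\eta\frac{\Delta_{qp}\,|\widehat u(q-p,\eta)|^2}{\Delta_{qp}^2+(\eta-2\ka(q-p))^2}.
\]
For a given $\xi$, there are exactly $\min(|\xi|,2N+1)$ admissible pairs with $q-p=\xi$. The integral of this term over $\ka\in\R$ is therefore $\frac\pi2Q_N(u)$. Also, by Plancherel's theorem in $\ka$, for every $y$ and $\xi=q-p$,
\[
\int_\R|(\cR_\ka U)_{qp}(y)|^2d\ka=\frac\pi{|\xi|}\int_0^\infty e^{-2\tau\Delta_{qp}}|\widetilde u(\xi,y-\tau)|^2d\tau\les\frac{\|\widetilde u(\xi)\|^2_{L^2_y}}{|\xi|}.
\]

Fix a bounded interval $I$. Let $\mathbf E$ and $\mathbf E'$ be the norms obtained from $E$ and $E'$ by replacing $\HS$ with $L^2_\ka(I;\HS)$. The last two computations, and the same ones for $\cR_\ka^*$, show that
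\[
\|\cR_\ka U\|_{\mathbf E}+\|\cR_\ka^*U\|_{\mathbf E}\les Q_N(u)^{\frac12},
\]
uniformly in $I$. The bound \eqref{RE} holds in these norms, because $\ka$ enters $\cR_\ka$ only through a factor of modulus one. As $u$ does not depend on $\ka$, the proof of \eqref{GE} gives
\[
\|\cG(Z)\|_{\mathbf E'}\les\mu\Big(1+\sup_\ka\|Z_\ka\|_E\Big)\|Z\|_{\mathbf E}.
\]
The norm $\|Z\|_{\mathbf E}$ is finite since $I$ is bounded. For small $c_s$, we conclude that $\|Z\|_{\mathbf E}\les Q_N(u)^{1/2}$, and then
\[
\int_I\big|(\cG(Z_\ka),\cR_\ka^*U)\big|\,d\ka\le\|\cG(Z)\|_{\mathbf E'}\|\cR_\ka^*U\|_{\mathbf E}\les\mu\,Q_N(u).
\]
Let $I$ increase to $\R$. By \eqref{Lam}, the quantity $\mathcal A_N(u):=\int_\R\Lambda(\ka;u)\,d\ka$ equals $\big(\frac\pi2+O(\mu)\big)Q_N(u)$. Since $1<\frac\pi2<2$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM2}]
Since $-\frac12<s<0$, summing two geometric series gives
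\[
\|u\|_{s,N}^2\sim\sum_{k\ge0}(2^kN)^{2s}Q_{2^kN}(u),
\]
uniformly in $N$. Hence there is $C_1=C_1(s)\ge1$ with the following property. If a smooth solution satisfies the hypothesis of Proposition \ref{PROP:AN} at all the scales $N'=2^kN$, on an interval containing $t=0$, then on that interval
\begin{equation}\label{equi}
\|u(t)\|_{s,N'}\le C_1\|u(0)\|_{s,N'}\qquad\text{for all these }N' .
\end{equation}

Let $\|u(0)\|_{H_0^{s,0}}\le R$. Choose $N=N(s,R)$ such that $2C_1R\,\gamma_{N'}\le c_s$ for all $N'\ge N$. Since $\|u\|_{s,N'}\le\|u\|_{s,N}$, the hypothesis holds as long as $\|u(t)\|_{s,N}\le2C_1R$. In that case \eqref{equi} improves this bound to $C_1R$. By continuity, \eqref{equi} holds for all $t\in\R$. In particular,
\[
\sup_{t\in\R}\|u(t)\|_{H_0^{s,0}}\le(2N)^{|s|}C_1R .
\]

Now let $\cB\subset\cS$ be precompact in $H_0^{s,0}$. Then $\sup_{u_0\in\cB}\|u_0\|_{s,N'}\to0$ as $N'\to\infty$. By \eqref{equi}, the same holds on the union of the orbits of $\cB$. Splitting the frequencies at $|\xi|=N'$, we have
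\[
\|u-u'\|_{H_0^{s,0}}\les(N')^{s+\frac12}\|u-u'\|_X+\|u\|_{s,N'}+\|u'\|_{s,N'} .
\]
Together with Theorem \ref{THM1}, this shows that the solution map is uniformly continuous from $\cB$ to $C([-T,T];H_0^{s,0})$, and that the union of the orbits is precompact in $H_0^{s,0}$. The extension argument at the end of Section \ref{SEC:proof} completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ANP} H.~Aratyn, E.~Nissimov, S.~Pacheva, \emph{Method of squared eigenfunction potentials in integrable hierarchies of KP type}, Comm. Math. Phys. 193 (1998).

\bibitem{Bo} J.~Bourgain, \emph{On the Cauchy problem for the Kadomtsev-Petviashvili equation}, Geom. Funct. Anal. 3 (1993).

\bibitem{CCR} A.~Chapouto, S.~Correia, J.~P.~Ramos, \emph{Gauge transform for the Korteweg-de Vries equation and well-posedness below the $H^{-1}$-scale}, arXiv:2601.15060.

\bibitem{CGKO} J.~Chung, Z.~Guo, S.~Kwon, T.~Oh, \emph{Normal form approach to global well-posedness of the quadratic derivative nonlinear Schr\"odinger equation on the circle}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 34 (2017).

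\bibitem{DV} M.~D.~Donsker, S.~R.~S.~Varadhan, \emph{On a variational formula for the principal eigenvalue for operators with maximum principle}, Proc. Nat. Acad. Sci. USA 72 (1975).

\bibitem{Dr} V.~S.~Dryuma, \emph{Analytic solution of the two-dimensional Korteweg-de Vries equation}, JETP Lett. 19 (1974).

\bibitem{FKT} J.~Feldman, H.~Kn\"orrer, E.~Trubowitz, \emph{Riemann surfaces of infinite genus}, CRM Monograph Series 20, Amer. Math. Soc., 2003.

\bibitem{Ha} M.~Hadac, \emph{Well-posedness for the Kadomtsev-Petviashvili II equation and generalisations}, Trans. Amer. Math. Soc. 360 (2008).

\bibitem{HHK} M.~Hadac, S.~Herr, H.~Koch, \emph{Well-posedness and scattering for the KP-II equation in a critical space}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009).

\bibitem{HST} S.~Herr, R.~Schippa, N.~Tzvetkov, \emph{The Cauchy problem for the periodic Kadomtsev-Petviashvili-II equation below $L^2$}, arXiv:2407.12222.

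\bibitem{He} P.~Hess, \emph{Periodic-parabolic boundary value problems and positivity}, Pitman Research Notes in Mathematics 247, Longman, 1991.

\bibitem{IM} P.~Isaza, J.~Mej\'ia, \emph{Local and global Cauchy problems for the Kadomtsev-Petviashvili (KP-II) equation in Sobolev spaces of negative indices}, Comm. Partial Differential Equations 26 (2001).

\bibitem{KT} T.~Kappeler, P.~Topalov, \emph{Global wellposedness of KdV in $H^{-1}(\T,\R)$}, Duke Math. J. 135 (2006).

\bibitem{KM} C.~E.~Kenig, Y.~Martel, \emph{Global well-posedness in the energy space for a modified KP II equation via the Miura transform}, Trans. Amer. Math. Soc. 358 (2006).

\bibitem{KV} R.~Killip, M.~Vi\c{s}an, \emph{KdV is well-posed in $H^{-1}$}, Ann. of Math. 190 (2019).

\bibitem{KVZ} R.~Killip, M.~Vi\c{s}an, X.~Zhang, \emph{Low regularity conservation laws for integrable PDE}, Geom. Funct. Anal. 28 (2018).

\bibitem{Kr} I.~M.~Krichever, \emph{Spectral theory of two-dimensional periodic operators and its applications}, Russian Math. Surveys 44 (1989).

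\bibitem{MT} T.~Mizumachi, N.~Tzvetkov, \emph{Stability of the line soliton of the KP-II equation under periodic transverse perturbations}, Math. Ann. 352 (2012).

\bibitem{MST} L.~Molinet, J.-C.~Saut, N.~Tzvetkov, \emph{Global well-posedness for the KP-II equation on the background of a non-localized solution}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 28 (2011).

\bibitem{Po} L.~Pompili, \emph{On the B\"acklund transform and the stability of the line soliton of the KP-II equation on $\R^2$}, preprint, 2024.

\bibitem{TT} H.~Takaoka, N.~Tzvetkov, \emph{On the local regularity of the Kadomtsev-Petviashvili-II equation}, Internat. Math. Res. Notices (2001).

\bibitem{ZS} V.~E.~Zakharov, A.~B.~Shabat, \emph{A scheme for integrating the nonlinear equations of mathematical physics by the method of the inverse scattering problem. I}, Funct. Anal. Appl. 8 (1974).

\end{thebibliography}

\end{document}
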